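# CIRCLE ACTIONS WITH COMMUTATIVE FIXED POINT ALGEBRA, PARTIAL HOMEOMORPHISMS AND THE RANGE OF THE ELLIOTT INVARIANT

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every unital, stably finite, classifiable C\*-algebra admits a saturated action of the circle whose fixed point algebra is commutative. Such an algebra is therefore the crossed product of a minimal homeomorphism, twisted by a line bundle, on a space of dimension at most three.

We also determine when the twist can be dispensed with. The algebra is the covariance algebra of a partial homeomorphism if and only if its $K_0$-group is the direct sum of a torsion-free subgroup containing the class of the unit and a subgroup on which all traces vanish.

It is the ordinary crossed product of a minimal homeomorphism if and only if, in addition, $\mathbf Z$ is a direct summand of its $K_1$-group.

## 1. Introduction

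A homeomorphism of a compact space gives rise to a C\*-algebra, and the algebra remembers its origin through the dual action of the circle, whose fixed points form a commutative subalgebra. Exel's structure theorem [10, 4.21] runs this process backwards. An algebra with a regular, semi-saturated circle action is the covariance algebra of a partial automorphism of the fixed point algebra. When the latter is commutative, everything is thus encoded in a homeomorphism between two open subsets of a space. Without regularity the same is true, except that a line bundle enters the description [1].

This raises the question of which C\*-algebras possess such an action. For simple algebras it contains an older question: which algebras are the crossed products of minimal homeomorphisms?

In dimension zero the answers have long been known. Exel showed that every AF-algebra is the covariance algebra of a partial homeomorphism [11]. By the work of Putnam, Herman, Giordano and Skau [20], [14], [12], the crossed products of minimal Cantor systems are the simple unital A$\mathbf T$-algebras of real rank zero with $K_1=\mathbf Z$.

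In higher dimensions, the strongest results known to us are those of Deeley, Putnam and Strung. They obtained the Jiang–Su algebra $\mathcal Z$ by breaking an orbit of a minimal homeomorphism [6]. They later realized large families of invariants, among them projectionless ones with finitely many extreme traces and real rank zero ones with torsion [7]. Li has shown that all classifiable algebras have twisted groupoid models [17], but his theorem does not provide a single transformation generating the groupoid.

Here we answer both questions for the unital algebras covered by the classification theorem. Call a C\*-algebra *classifiable* if it is unital, separable, simple, nuclear and $\mathcal Z$-stable, and satisfies the Universal Coefficient Theorem. Our main result, Theorem (7.3), says the following about a stably finite classifiable algebra $B$.

First, $B$ always has a saturated circle action, that is, one with large spectral subspaces, whose fixed point algebra is $C(X)$ with $\dim X\le3$. So $B$ is a non-commutative principal circle bundle over an ordinary space.

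Second, $B$ is the covariance algebra of a partial homeomorphism exactly when
$$K_0(B)=H\oplus S,\qquad H\text{ torsion-free},\quad [1]\in H,\quad \tau_*(S)=0\ \text{ for every trace }\tau .$$

Third, $B$ is the crossed product of a minimal homeomorphism exactly when this condition holds and $K_1(B)$ has $\mathbf Z$ as a direct summand.

The displayed condition is automatic when $K_0(B)$ is torsion-free. It can fail for a group as small as $\mathbf Z\oplus\mathbf Z/2$.

We construct our spaces as inverse limits of complexes of tiles, in the manner of the Bratteli–Vershik models [14], [11] and of substitution tilings [3]. The associated algebras are limits of subhomogeneous algebras of the kind used by Elliott [8] and Li [17]. The new difficulty is that an orbit is linearly ordered. The blocks of a connecting map form a word, and they cannot be permuted at will. Each permitted rearrangement must be built into the space as a cell, and these cells create unwanted classes in $K_1$.

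To remove those classes we let the cells at level $n$ present a free nilpotent group of class $n$. The classes born at one level then die at the next, because the next group maps into a central extension of the previous one. This choice is suggested by Stallings' work on homology and central series [22]. To carry it out we need finite presentations in which all deductions can be made with positive words. They are supplied by Theorem (4.4), which is related to the classical fact that subsemigroups of nilpotent groups have groups of fractions [19].

Section (2) fixes notation and quotes the results we use. The obstructions are found in section (3). Section (4) contains the group theory, and section (5) turns presentations into partial homeomorphisms. The inductive construction occupies section (6), and in section (7) we compute the traces and draw the conclusions. Non-unital algebras are not treated.

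## 2. Partial Homeomorphisms and their C\*-Algebras

All compact spaces will be metrizable, and a trace will mean a tracial state. Let $X$ be compact, let $h\colon U\to V$ be a homeomorphism between open subsets of $X$, and let $L$ be a Hermitian line bundle on $X$.

For $x\in X$, and for the integers $k$ such that $h^k(x)$ is defined, introduce lines $L_x^{(k)}$ by
$$L^{(0)}_x=\mathbf C,\qquad L_x^{(k+1)}=L_x^{(k)}\otimes L_{h^k(x)} .$$
Let $\mathcal H_x$ be their orthogonal sum. A function $f\in C(X)$ acts on the $k$-th line as the scalar $f(h^k(x))$. A continuous section $\zeta$ of $L$ which vanishes off $U$ sends a vector $v$ of that line to $v\otimes\zeta(h^k(x))$.

**2.1. Definition.** *$C^*(X,h,L)$ is the C\*-algebra generated by these operators on $\bigoplus_x\mathcal H_x$. Its representation on $\mathcal H_x$ is denoted by $\lambda_x$. We omit $L$ when it is trivial.*

Conjugation by the operators $\mathrm{diag}(z^k)$ is a circle action with fixed point algebra $C(X)$. It is saturated when $U=V=X$. An equivariant homomorphism which is injective on the fixed point algebra is injective [10, 2.9]. Hence $C^*(X,h,L)$ is the crossed product of $C(X)$ by the Hilbert bimodule of sections vanishing off $U$ [1], and $C^*(X,h)$ is Exel's covariance algebra.

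There is a cyclic exact sequence
$$\cdots\to K^i(V)\xrightarrow{\ \delta\ }K^i(X)\to K_i(C^*(X,h,L))\to K^{i+1}(V)\to\cdots,\qquad \delta(y)=y-[L]\,h^*(y).$$
This is [10, 7.1] for trivial $L$, and [15, Theorem 8.6] in general. It comes from the Toeplitz extension, and so is natural under restriction of $h$ to a smaller open set.

**2.2. Proposition.** *If $h$ has no periodic points, restriction to $C(X)$ identifies the traces of $C^*(X,h,L)$ with the probability measures $\mu$ for which $h$ carries $\mu|_U$ to $\mu|_V$.*

**Proof.** For $k\ne0$, a dense set of elements $b$ of the $k$-th spectral subspace have compact support in the domain of $h^k$. For such $b$ there are real functions $f_i$ with $\sum f_i^2=1$ and $f_ibf_i=0$. So every trace vanishes on $b$, and is determined by a measure. The identity $\tau(\zeta\zeta^*)=\tau(\zeta^*\zeta)$ says that this measure is invariant. Conversely, an invariant measure composed with the conditional expectation onto $C(X)$ is a trace. ∎

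**2.3. Proposition.** *Let $h$ be a minimal homeomorphism of an infinite compact space $X$, and let $h_0$ be its restriction to the complement of one point. Put*
$$B=C^*(X,h,L),\qquad B^0=C^*(X,h_0,L)\subseteq B,\qquad \omega=[L]-[1]\in K_0(B^0).$$

(a) *Restriction is a bijection between the traces of $B$ and those of $B^0$.*

(b) *The inclusion induces an isomorphism $K_0(B^0)/\mathbf Z\omega\cong K_0(B)$.*

(c) *If $L$ is trivial then $K_1(B)\cong K_1(B^0)\oplus\mathbf Z$. If $\omega$ has infinite order then $K_1(B)\cong K_1(B^0)$.*

**Proof.** All orbits of $h_0$ are infinite. So an $h_0$-invariant probability measure has no atoms and is $h$-invariant, which proves (a).

Let $V$ be the range of $h_0$. Then $K^1(V)=K^1(X)$ and $K^0(X)=K^0(V)\oplus\mathbf Z[1]$. Compare the two exact sequences. In degree one the maps $\delta$ coincide. In degree zero the cokernel for $h$ is the quotient of the cokernel for $h_0$ by $\delta[1]=-\omega$. The kernel for $h$, modulo the kernel for $h_0$, is $\{m\in\mathbf Z:m\omega=0\}$. This gives (b), together with an exact sequence
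$$0\to K_1(B^0)\to K_1(B)\to\{m\in \mathbf Z:m\omega=0\}\to0,$$
from which (c) follows. ∎

**2.4. Definition.** *A datum $(G_0,u,G_1,\Delta,\rho)$ consists of countable abelian groups $G_0$ and $G_1$, an element $u\in G_0$, a non-empty metrizable Choquet simplex $\Delta$, and a continuous affine map $\rho\colon\Delta\to\mathrm{Hom}(G_0,\mathbf R)$ with $\rho(x)(u)=1$ for all $x$.*

The *invariant* of a unital separable algebra with a trace is the datum formed by $K_0$, the class of the unit, $K_1$, the trace simplex, and the pairing of traces with $K_0$. We rely on the following two results.

**2.5. Theorem** ([13], [9], [23], [4]; see [21, §1] for this formulation). *Stably finite classifiable algebras with isomorphic invariants are isomorphic.*

**2.6. Theorem** ([2]). *If the space $X$ in (2.3) has finite covering dimension, then $B$ and $B^0$ are stably finite and classifiable.*

## 3. Two Obstructions

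**3.1. Definition.** *A datum is split if $G_0=H\oplus S$, where $H$ is torsion-free, $u\in H$, and $\rho(x)$ vanishes on $S$ for every $x\in\Delta$.*

**3.2. Theorem.** *Let $h$ be a partial homeomorphism of a compact space $X$, without periodic points. If $B=C^*(X,h)$ has a trace, then its invariant is split.*

**Proof.** Let $M$ be the locally compact Hausdorff space obtained from
$$\big(X\times(0,1)\big)\ \cup\ \big(U\times\{1\}\big)\ \cup\ \big(V\times\{0\}\big)$$
by identifying $(x,1)$ with $(h(x),0)$. Choose a strictly positive $f\in C_0(U)$, and extend $f$ and $f\circ h^{-1}$ by zero. Let the points of $M$ move upwards with speed
$$s(1-s)+sf(x)+(1-s)f(h^{-1}(x))\qquad\text{at }(x,s).$$
This function is continuous, bounded and positive on $M$. It is $O(1-s)$ if $x\notin U$, and $O(s)$ if $x\notin V$. We therefore get a complete flow.

The set $X\times\{1/2\}$ is a transversal meeting every orbit, and the reduction of the flow to it is the groupoid of $h$. Hence $B$ is Morita equivalent to $C_0(M)\rtimes\mathbf R$ [18]. Connes' Thom isomorphism [5] now gives
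$$K_0(B)\cong K^1(M).$$
This identification is natural with respect to maps $\pi\colon X'\to X$ which intertwine $h$ with a partial homeomorphism $\pi^{-1}(U)\to\pi^{-1}(V)$, provided that $f\circ\pi$ is used on $X'$.

Let $M^+$ be the one-point compactification. The determinant splits $K^1(M)$ as $H\oplus S$, where $H$ consists of the classes of scalar unitaries and $S$ of the classes of unitaries of determinant one. The group $H=\check H^1(M^+;\mathbf Z)$ is torsion-free.

We claim that $[1]$ corresponds, up to sign, to the scalar unitary $e^{2\pi is}$. For $U=\emptyset$ this follows by mapping $X$ to a point. In general, consider $X\times[0,1]$ with the partial homeomorphism $h\times\mathrm{id}$ defined on $U\times(0,1]$, and let $\widehat M$ be the corresponding space. The complement of its fibre over $0$ is $M\times(0,1]$, which has trivial $K$-theory. So restriction to that fibre is an isomorphism, and the claim holds for $\widehat M$. Restricting to the fibre over $1$ proves it for $M$. In particular $[1]\in H$.

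It remains to show that traces vanish on $S$. Take a countable Boolean algebra of Borel subsets of $X$ which contains a basis of the topology and is stable under images and preimages by $h$. Its indicator functions generate an algebra $C(X')\supseteq C(X)$, with $X'$ zero-dimensional. The map $h$ lifts to a homeomorphism $h'$ between the preimages of $U$ and $V$. Every invariant measure on $X$ defines an invariant measure on $X'$. By (2.2), all traces of $B$ extend to $B'=C^*(X',h')$.

The compactified flow space of $h'$ has dimension one, and $SU(n)$ is simply connected. So every unitary of determinant one on that space is null-homotopic. By naturality $S$ has zero image in $K_0(B')$, and the conclusion follows. ∎

The second obstruction is well known.

**3.3. Proposition.** *If $h$ is a minimal homeomorphism of a compact space $X$, then $\mathbf Z$ is a direct summand of $K_1(C(X)\rtimes_h\mathbf Z)$.*

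**Proof.** This group maps onto the group of $h$-invariant elements of $K^0(X)$. By minimality these have constant rank, and the rank of $[1]$ is one. ∎

## 4. Flexible Presentations of Nilpotent Groups

Let $\Gamma$ be a group with a homomorphism $\ell\colon\Gamma\to\mathbf Z$, called the *length*. Consider a finite alphabet $A$ in which each letter has a *value* in $\Gamma$. We require that the values have positive length and generate $\Gamma$ as a group. Words never contain inverses of letters. The length of a word always means the length of its value, not the number of its letters.

Let $R$ be a finite set of *relations* $r=(v_r,w_r)$, these being pairs of non-empty words with the same value. A *move* replaces a subword $v_r$ by $w_r$, or $w_r$ by $v_r$. Its *count* is the basis vector $e_r\in\mathbf Z^R$ in the first case and $-e_r$ in the second. The count of a finite sequence of moves is the sum of the counts. An infinite word $a_1a_2\cdots$ is *rich* if it contains every letter infinitely often.

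**4.1. Definition.** *$(A,R)$ is a flexible presentation of $\Gamma$ if every rich word $y$ has the following two properties.*

(i) *For each $g\in\Gamma$ there is a prefix $y_0$ of $y$ such that $gy_0$ is the value of a word.*

(ii) *If the words $v$ and $w$ have the same value, there is a prefix $y_0$ of $y$ such that $vy_0$ can be turned into $wy_0$ by moves.*

In both conditions, any longer prefix works as well. Flexibility is preserved by *padding*, which replaces $R$ by the set of all pairs $(v_rx,w_rx)$, where $x$ runs over the words with a fixed number of letters.

**4.2. Proposition.** *If $(A,R)$ is flexible, then $\Gamma$ is the group with generators $A$ and relations $v_r=w_r$.*

**Proof.** Let $f$ be a map from $A$ to a group which respects the relations, and extend it to words. By (ii), $f(v)$ depends only on the value of $v$. Fix a rich word. Given $g\in\Gamma$, choose a prefix $y_0$ and a word $v$ with $gy_0=v$, and put $F(g)=f(v)f(y_0)^{-1}$. This is independent of the choices. Also $F(1)=1$ and $F(ag)=f(a)F(g)$ for $a\in A$. So $F$ is a homomorphism extending $f$. ∎

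We shall need to prescribe the count of the moves in (ii). Let $\widetilde\Gamma$ be the group generated by $A$ and by central elements $e_r$, subject to $v_r=w_re_r$. By (4.2) it is a central extension of $\Gamma$. We use the same symbol for an element of $\mathbf Z^R$ and for its image in $\widetilde\Gamma$.

**4.3. Proposition.** *Let $(A,R)$ be flexible. Suppose that $v=wm$ in $\widetilde\Gamma$, where $v,w$ are words and $m\in\mathbf Z^R$. Then each rich word has a prefix $y_0$ such that $vy_0$ can be turned into $wy_0$ by moves with count exactly $m$.*

**Proof.** We apply finite sequences of moves to infinite words. Such a sequence changes only a finite prefix, and preserves its length.

Any rich word can be moved to one which begins with a prescribed word $z$. Indeed, by (i) it has a prefix with the same value as some word $zz'$, and (ii) applies to the rich tail which follows that prefix. Consequently, if an element of $\mathbf Z^R$ is the count of a sequence of moves from some word to itself, it is the count of such a sequence on every rich word.

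Let $\Omega$ be the set of pairs $(y,k)$, with $y$ rich and $k\in\mathbf Z^R$, modulo the identifications $(y,k)\sim(y',k+k')$ whenever moves with count $k'$ lead from $y$ to $y'$. Placing a letter $a$ in front of $y$ defines a map of $\Omega$ to itself. By the previous paragraph this map is onto.

It is also injective. Suppose that $(ay,k)\sim(ay',k')$. Then $y$ and $y'$ differ only in prefixes having the same value. By (ii), $(y,k)\sim(y',k'')$ for some $k''$. So $k''-k'$ is the count of a sequence of moves from $ay'$ to itself, and hence of one from $y'$ to itself. Thus $(y,k)\sim(y',k')$.

These permutations of $\Omega$, together with the translations of the second coordinate, satisfy the defining relations of $\widetilde\Gamma$. So $\widetilde\Gamma$ acts on $\Omega$, and $(vy,0)\sim(wy,m)$ for every rich $y$. Since $v$ and $w$ have the same length, this is the assertion. ∎

Now suppose that $[\Gamma,\Gamma]$ is generated by elements $z_1,\dots,z_k$ with the following properties. Each $N_j=\langle z_j,\dots,z_k\rangle$ is normal, and $N_j/N_{j+1}$ is infinite cyclic and central in $\Gamma/N_{j+1}$, where $N_{k+1}=1$. Finitely generated free nilpotent groups have such elements.

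**4.4. Theorem.** *Let $A=A_0\times\{-1,0,1\}^k$. Suppose that the letter $(a,i_1,\dots,i_k)$ has value*
$$a'\,z_1^{i_1}\cdots z_k^{i_k}\,a'',$$
*where $a',a''\in\Gamma$ depend only on $a\in A_0$. If these values have positive length and generate $\Gamma$, there is a finite set $R$ such that $(A,R)$ is flexible.*

**Proof.** We use induction on $k$. If $k=0$ then $\Gamma$ is abelian. Take the relations $(ab,ba)$, together with relations whose differences generate the kernel of $\mathbf Z^A\to\Gamma$. A long prefix of a rich word supplies as many copies of each letter as we wish, and both conditions follow.

Let $k>0$ and put $z=z_k$. Write $A=\bar A\times\{-1,0,1\}$, and call the last coordinate of a letter its *charge*. Since $z$ is central, the value of a word is that of its uncharged version times $z^Q$, where $Q$ is the total charge.

By induction $\Gamma/\langle z\rangle$ has a flexible presentation $(\bar A,\bar R)$. For $r\in\bar R$ the uncharged words satisfy $v_r=w_rz^{m_r}$ in $\Gamma$, for some integer $m_r$. Choose $M\geq1$ with $|m_r|\le M$ for all $r$. Let $R$ consist of two families:

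- all pairs $\big((a,i)(b,j),\ (a,i')(b,j')\big)$ with $i+j=i'+j'$;
- all pairs of words with equal values whose underlying $\bar A$-words are $v_rx$ and $w_rx$, where $r\in\bar R$ and $x$ has $M$ letters.

The first family allows us to redistribute the charge of a word in any way that preserves the total.

To check (i), the inductive hypothesis gives $gy_0=vz^m$ for some word $v$ and integer $m$. Extend the prefix by a block containing at least $|m|$ uncharged letters, and absorb $z^m$ by charging them.

To check (ii), choose a prefix $y_0$ and a sequence of $\bar R$-moves between the words underlying $vy_0$ and $wy_0$. Define the *slack* of a word as its number of letters minus the absolute value of its total charge. The slack is at least the number of uncharged letters. So we can extend the prefix to $y_0y_1$ in such a way that $y_1$ has at least $M$ letters and $vy_0y_1$ has arbitrarily large slack.

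We lift the moves one at a time. For a move $v_r\to w_r$, let $x$ consist of the $M$ letters following $v_r$. If the slack is at least the number of letters of $v_rx$, we can remove all charge from this subword. A relation of the second family then replaces it by $w_rx$, with charge $m_r$ placed on $x$. Reverse moves are treated alike.

Each lifted move changes the slack by a bounded amount, and the number of moves was fixed before $y_1$ was chosen. So, for suitable $y_1$, all the moves can be lifted. The final word has the same underlying word and the same value as $wy_0y_1$. As $z$ has infinite order, it has the same total charge, and a last redistribution finishes the proof. ∎

## 5. Tiles and Substitutions

**5.1. Definition.** *A tile system consists of a flexible presentation $(A,R)$ of a group $\Gamma$, a letter $c\in A$, and a connected pointed finite complex $W$ with $\dim W\le3$ and $H^1(W;\mathbf Z)=0$. Its tiles are:*

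- *the letters;*
- *the points of $W$, each of length $\ell(c)$, with the base point identified with $c$;*
- *the mixed tiles $(r,s)$, for $r\in R$ and $0<s<1$, of length $\ell(v_r)$.*

A *string* is a finite concatenation of tiles. We let $(r,0)$ and $(r,1)$ stand for the strings $v_r$ and $w_r$.

Let $X$ be the set of *positions* $(t,k)$, where $t$ is a tile and $k$ is an integer with $0\le k<\ell(t)$. We make it a finite complex. Begin with the positions in the letters other than $c$ and with $\ell(c)$ copies of $W$. For each $r$ and $k$, attach the interval $s\mapsto((r,s),k)$, running from the $k$-th position of the word $v_r$ to the $k$-th position of $w_r$. A string of length $m$ determines a point of $X^m$, and this gives a topology on strings. In particular a move is traced out by a path of strings.

The last positions of tiles form a closed subset of $X$, and so do the first positions. Let $U$ and $V$ be their respective complements. Then
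$$h(t,k)=(t,k+1)$$
is a homeomorphism from $U$ onto $V$, whose orbits are the tiles.

Given a line bundle $L$ on $X$, put $E=C^*(X,h,L)$. Write $\lambda_t$ and $\mathcal H_t$ for the objects attached to the first position of $t$. Let $\xi(L)\in H^2(W)$ be the sum of the Chern classes of $L$ over the $\ell(c)$ copies of $W$. The Chern class identifies $\widetilde K^0(W)$ with $H^2(W)$.

**5.2. Proposition.** *Define $\partial\colon\mathbf Z^A\to\mathbf Z^R$ by $(\partial\kappa)(r)=\kappa(w_r)-\kappa(v_r)$, where $\kappa$ is extended additively to words. Then*
$$K_0(E)=\mathrm{Hom}(\Gamma,\mathbf Z)\oplus H^2(W),$$
*and there is an exact sequence*
$$0\to\mathrm{coker}\,\partial\to K_1(E)\to K^1(W)\to0.$$
*The class of a projection is $(\kappa,y)$, where $\kappa(a)$ is its rank under $\lambda_a$ and $y$ is the Chern class of its range over $W$. In particular $[L]-[1]=(0,\xi(L))$.*

**Proof.** The mixed tiles carry the ideal $\bigoplus_rC_0((0,1),M_{\ell(v_r)})$. The quotient is the sum of a matrix algebra for each letter other than $c$ and the endomorphism algebra of the bundle $(\mathcal H_w)_{w\in W}$. As $s$ tends to $0$ or $1$, the representation $\lambda_{(r,s)}$ tends to the direct sum of the $\lambda_a$ over the letters of $v_r$ or $w_r$. Hence the exponential map from $\mathbf Z^A\oplus H^2(W)$ to $\mathbf Z^R$ is, up to sign, $\partial$ on the first summand and zero on the second. Its kernel is identified by (4.2).

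For the last assertion, a projection over $C(X)$ representing $L$ has range $\bigoplus_kL^{(k)}_{(w,0)}\otimes L_{(w,k)}$ at $w\in W$. ∎

**5.3. Definition.** *A substitution from one tile system to another assigns to each tile $t$ of the first a string $\sigma(t)$ of the second, of the same length. It is required to be continuous on $W$ and on each $\{r\}\times[0,1]$, where $\sigma(r,0)=\sigma(v_r)$ and $\sigma(r,1)=\sigma(w_r)$ are formed by concatenation.*

Suppose that we have a tile system at each level $n\ge1$, and substitutions $\sigma_n$ from level $n+1$ to level $n$. Sending $(t,k)$ to the $k$-th position of $\sigma_n(t)$ defines a continuous map $X_{n+1}\to X_n$. The preimage of $U_n$ lies in $U_{n+1}$. The map $h_{n+1}$ carries this preimage onto that of $V_n$, and covers $h_n$ there.

Choose a line bundle $L_1$ on $X_1$. Denote its pull-backs to $X_n$ and to $X=\varprojlim X_n$ by $L_n$ and $L$. Pulling back functions and sections gives unital homomorphisms $\gamma_n\colon E_n\to E_{n+1}$. Indeed, if $\sigma_n(t)=t_1\cdots t_m$, then on the generators
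$$\lambda_t\circ\gamma_n=\bigoplus_i\ 1_{F_i}\otimes\lambda_{t_i},\tag{1}$$
where $F_i$ is the tensor product of the fibres of $L_n$ at all positions preceding $t_i$.

Fix metrics on the $X_m$. Call a string of level $n$ *dense* if, for every $m\le n$, the images of its positions are $1/n$-dense in the image of $X_n$ in $X_m$.

**5.4. Proposition.** *Suppose that every string $\sigma_n(t)$ begins and ends with the letter $c_n$ and has length at least $n$, and that $\sigma_n(c_{n+1})$ is dense. Then $X$ is infinite, $\dim X\le3$, and $X$ has a minimal homeomorphism $h$ for which $\varinjlim E_n$ is an algebra $B^0$ as in (2.3).*

**Proof.** Let $U$ and $V$ be the unions of the preimages in $X$ of the $U_n$ and the $V_n$. The $h_n$ define a homeomorphism $h_0\colon U\to V$.

If $x\notin U$, then $x_{n+1}$ is the last position of a tile, so $x_n$ is the last position of $c_n$, for all $n$. These positions do form a point of $X$. Thus $X\setminus U$ is a single point, and so is $X\setminus V$. It follows that $h_0$ extends to a homeomorphism $h$ of $X$.

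The $h_0$-orbit of any point projects onto all positions of some tile of level $n+2$. It therefore projects onto all positions of $c_{n+1}$, and hence onto all those of $\sigma_n(c_{n+1})$. So every orbit is infinite and dense. The dimension bound holds because $\dim X_n\le3$.

Finally, pull-back gives an equivariant homomorphism from $\varinjlim E_n$ onto $C^*(X,h_0,L)$. It is an isomorphism on fixed point algebras, and so is injective. ∎

## 6. The Inductive Construction

Fix a datum $(G_0,u,G_1,\Delta,\rho)$. We treat two cases together.

- In the *twisted case* the datum is arbitrary, and $S$ is the torsion subgroup of $G_0$.
- In the *untwisted case* the datum is split, and $S$ is as in (3.1).

In both cases $G_0/S$ is torsion-free and $\rho$ vanishes on $S$.

Choose generators $g_1=u,g_2,\dots$ of $G_0$. Let $S_n$ be the intersection of $\langle g_1,\dots,g_n\rangle$ with $S$, and let $H_n$ be its image in $G_0/S$. As $H_n$ is free, we may identify $\langle g_1,\dots,g_n\rangle$ with $H_n\oplus S_n$. The inclusions then take the form
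$$(\kappa,y)\mapsto(\kappa,\ y+\beta_n(\kappa)),\qquad\beta_n\in\mathrm{Hom}(H_n,S_{n+1}).$$
In the untwisted case we take each $g_i$ in $H$ or in $S$, and use the given splitting, so that $\beta_n=0$. Put $\Lambda_n=\mathrm{Hom}(H_n,\mathbf Z)$. Also write $G_1$ as an increasing union of finitely generated subgroups $J_n$, with $J_1=0$.

Let $P(\mathbf Z)=S^2$ and $P(\mathbf Z/m)=S^1\cup_me^2$. Decompose $S_n$ and $J_n$ into cyclic groups. Let $W_n'$ be the wedge of the spaces $P(C)$ for the summands $C$ of $S_n$, and of the suspensions of $P(C)$ for those of $J_n$.

In the untwisted case put $W_n=W_n'$ and $\xi_n=0$. In the twisted case put $W_n=W_n'\vee S^2$, and let $\xi_n$ generate the second cohomology of the additional sphere. Thus
$$H^1(W_n)=0,\qquad H^2(W_n)=S_n\oplus\mathbf Z\xi_n,\qquad K^1(W_n)=J_n .$$

The group $\Gamma_n$ will be free nilpotent of class $n$ on a basis of $\Lambda_n$. So $\mathrm{Hom}(\Gamma_n,\mathbf Z)=H_n$, and we take $u$ as the length.

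**6.1. Lemma.** *Let $(A,R)$ be a flexible presentation of $\Gamma_n$, and let $c\in A$. There is a word with finitely many marked occurrences of $c$, and a pointed map $f_j\colon W_{n+1}\to W_n$ for each mark, such that:*

(a) *$\sum_jf_j^*$ is the inclusion on $S_n$ and on $J_n$, and sends $\xi_n$ to $\xi_{n+1}$;*

(b) *if $x_j$ is the part of the word following the $j$-th mark, then*
$$\sum_j\kappa(x_j)\,f_j^*\xi_n\equiv\beta_n(\kappa)\pmod{\mathbf Z\xi_{n+1}}\qquad\text{for }\kappa\in H_n.$$

*Both properties persist when the word is placed inside a longer one.*

**Proof.** Every homomorphism $C\to C'$ of cyclic groups is induced on $H^2$ by a pointed map $P(C')\to P(C)$. For $C=\mathbf Z$ this is Hopf's theorem. When both groups are finite, realize the dual homomorphism on fundamental groups. In the remaining case the homomorphism is zero.

The matrix entries of the inclusions $S_n\to S_{n+1}$ and $J_n\to J_{n+1}$ are therefore induced by maps between wedge summands. Extend each of these maps by the constant map, and give it its own marked letter. This settles the untwisted case.

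In the twisted case add one more mark, whose map is the identity on the additional sphere and is constant on $W'_{n+1}$. Now (a) holds, and the sum in (b) lies in $\mathbf Z\xi_{n+1}$.

Let $x$ be empty or a letter, and let $y\in S_{n+1}$. Append the block $cxc$ and mark its two ends. Attach to them maps into the additional sphere of $W_n$ which pull $\xi_n$ back to $y$ and $-y$. These maps exist because $\dim W_{n+1}\le3$. This leaves (a) intact and adds $\kappa(xc)y$ to the sum in (b), modulo $\mathbf Z\xi_{n+1}$. The classes of the words $xc$ generate $\Lambda_n$, so finitely many such blocks produce $\beta_n$.

The last assertion follows from $\sum f_j^*\xi_n=\xi_{n+1}$. ∎

We next prepare the traces. Put $\eta_n=2^{-n}$, $\varepsilon_1=1$ and $\varepsilon_{n+1}=\eta_n\varepsilon_n/4$. On $\mathrm{Hom}(H_n,\mathbf R)$ use the norm $\max_{i\le n}|d(g_i)|$, and let $P_n$ be the affine hyperplane on which $d(u)=1$.

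By Lazar and Lindenstrauss [16], $\Delta$ is the inverse limit of finite-dimensional simplices $\Delta_n$ under affine surjections $p_n\colon\Delta_{n+1}\to\Delta_n$. Let $\pi_n\colon\Delta\to\Delta_n$ be the projections. The affine functions factoring through these are dense among the continuous affine functions on $\Delta$. After passing to a subsequence, and taking $\Delta_1$ to be a point, we can therefore choose affine maps $\rho_n\colon\Delta_n\to P_n$ with
$$\|\rho_n(\pi_n(x))-\rho(x)|_{H_n}\|\le\varepsilon_n\qquad\text{for }x\in\Delta.\tag{2}$$

The *direction* of a letter of level $n$ is the point of $P_n$ obtained by dividing its class in $\Lambda_n$ by its length. The *frequency vector* of a string assigns to each tile the fraction of the total length which that tile occupies.

**6.2. Proposition.** *There are tile systems $(A_n,R_n,c_n,W_n)$ over $\Gamma_n$, and substitutions $\sigma_n$ satisfying the hypotheses of (5.4), with the following properties. Each letter of $A_n$ has a type, which is a vertex of $\Delta_n$.*

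(i) *The directions of the letters of type $i$ lie within $4\varepsilon_n$ of $\rho_n(i)$. Their convex hull contains the closed ball in $P_n$ of radius $2\varepsilon_n$ about $\rho_n(i)$.*

(ii) *In every string $\sigma_n(t)$, the tiles other than letters have total frequency at most $\eta_n$.*

(iii) *For each vertex $j$ of $\Delta_{n+1}$ there is a probability vector $q^j$ on $A_n$ whose distribution of types is $p_n(j)$. For every letter $a$ of type $j$, the frequency vector of $\sigma_n(a)$ is within $3\eta_n$ of $q^j$ in the $\ell_1$-norm.*

**Proof.** At level one $\Gamma_1=\mathbf Z$. Take one letter, of length one, and no relations. Suppose that level $n$ has been constructed, and write $c=c_n$.

*Step 1: a dense string.* Choose a dense string $D$ of level $n$, and $s_0\in(0,1)$ larger than the parameters of all its mixed tiles. Slide each mixed tile $(r,s)$ of $D$ down to $v_r$, and each tile from $W_n$ to $c$. This is a path from $D$ to a word $D^0$ which avoids all mixed tiles with parameter greater than $s_0$.

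Let $Z$ be the concatenation of $D^0$, the marked word of (6.1), and all the letters of $A_n$.

*Step 2: the next group.* The restriction map $\Lambda_{n+1}\to\Lambda_n$ has finite cokernel. Choose a basis of $\Lambda_{n+1}$ containing a basis of its kernel, and form $\Gamma_{n+1}$ on it.

The group $\widetilde\Gamma_n$ of (4.3) is nilpotent of class at most $n+1$. So the restriction map lifts to a homomorphism
$$\widetilde\varphi\colon\Gamma_{n+1}\to\widetilde\Gamma_n$$
which sends the generators lying in that kernel to $1$. Let $\varphi\colon\Gamma_{n+1}\to\Gamma_n$ be the induced map. A subgroup of a finitely generated nilpotent group has finite index if its image in the abelianization does. Hence there is $e\ge1$ such that all $e$-th powers in $\Gamma_n$ lie in the range of $\varphi$.

Choose $z_1,\dots,z_k$ for $\Gamma_{n+1}$ as in (4.4). Let $\Sigma$ be the finite family of elements $gz_1^{i_1}\cdots z_k^{i_k}$, where $g$ is $1$ or a free generator, and $i_1,\dots,i_k\in\{-1,0,1\}$. By (4.1.i) there is a word $y$ such that, for every $s\in\Sigma$, the element $\varphi(s)y$ is the value of a word $y_s$. Put
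$$T=Zc\,(yZc)^{e-1}.$$
Since $yT$ is an $e$-th power, its value is $\varphi(a'')$ for some $a''\in\Gamma_{n+1}$.

*Step 3: the letters.* Fix a vertex $j$ of $\Delta_{n+1}$. By (i), every point of $P_n$ within $2\varepsilon_n$ of $\rho_n(p_n(j))$ is the mean direction of a probability vector on $A_n$ with type distribution $p_n(j)$. Indeed, realize the same displacement from $\rho_n(i)$ within each type $i$, and average over the types.

By (2), $\rho_{n+1}(j)|_{H_n}$ is within $\varepsilon_n+\varepsilon_{n+1}$ of $\rho_n(p_n(j))$. Let $q^j$ be a vector as above for this point.

Let $d$ be a vertex of the closed ball in $P_{n+1}$ of radius $3\varepsilon_{n+1}$ about $\rho_{n+1}(j)$; this ball is a polytope. Since
$$\varepsilon_n+\varepsilon_{n+1}+3\varepsilon_{n+1}/\eta_n\le2\varepsilon_n,$$
there is also a vector $q'$ as above for the restriction of $\rho_{n+1}(j)+(d-\rho_{n+1}(j))/\eta_n$. The vector
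$$q=(1-\eta_n)q^j+\eta_nq'$$
has mean direction $d|_{H_n}$, and is within $2\eta_n$ of $q^j$.

For a large integer $N$, form the word
$$Y_{j,d}=c^e\prod_{b\in A_n}b^{\,e\lfloor Nq_b/(e\ell(b))\rfloor}.$$
Its class in $\Lambda_n$ is $Nd|_{H_n}+O(1)$, and its value is $\varphi(a_{j,d})$ for some $a_{j,d}\in\Gamma_{n+1}$. We may multiply $a_{j,d}$ by powers of the generators in the kernel of $\Lambda_{n+1}\to\Lambda_n$. In this way we arrange that its class in $\Lambda_{n+1}$ is $Nd+O(1)$.

Let $A_{n+1}$ be the set of triples $a=(j,d,s)$ with $s\in\Sigma$. Give this letter the type $j$ and the value $a_{j,d}\,s\,a''$, and put
$$\sigma^0(a)=Y_{j,d}\,y_s\,T .$$
The value of $\sigma^0(a)$ is $\varphi(a)$. This word begins and ends with $c$, and contains $Z$ in its interior. Let $c_{n+1}$ be any of the new letters.

As $N\to\infty$, the length of $a$ tends to infinity, its direction tends to $d$, and the frequency vector of $\sigma^0(a)$ tends to $q$. Fix $N$ so large that:

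- every direction is within $\varepsilon_{n+1}$ of the corresponding $d$;
- every frequency vector is within $\eta_n/2$ of the corresponding $q$;
- every new letter has length at least $n$, and at least $4/\eta_n$ times the length of $Z$ and of each tile of level $n$.

The first requirement gives (i) at level $n+1$.

*Step 4: the relations.* The values of the new letters generate $\Gamma_{n+1}$, because their quotients include the conjugates of all the free generators by one element $a_{j,d}$. So (4.4) supplies relations making the presentation flexible.

For each $a\in A_{n+1}$ choose $m(a)\in\mathbf Z^{R_n}$ such that
$$\widetilde\varphi(a)=\sigma^0(a)\,m(a)\quad\text{in }\widetilde\Gamma_n,$$
and extend $m$ additively to words. For each new relation $(v,w)$ we then have $\sigma^0(v)=\sigma^0(w)\,(m(w)-m(v))$ in $\widetilde\Gamma_n$. This remains true when the initial letter $c$ is deleted from both words.

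The image under $\sigma^0$ of any infinite word over $A_{n+1}$ is rich. Apply (4.3), and use the compactness of the space of infinite words. We find that, for all words $x$ with sufficiently many letters, $\sigma^0(vx)$ can be turned into $\sigma^0(wx)$ by moves with count $m(w)-m(v)$ which do not touch the first letter. With one more letter in $x$, they need not touch the last letter either.

Pad the relations accordingly, and call the result $R_{n+1}$. The presentation is still flexible. For each $r\in R_{n+1}$ we have chosen moves from $\sigma^0(v_r)$ to $\sigma^0(w_r)$ with count
$$m(w_r)-m(v_r).\tag{3}$$

*Step 5: the substitution.* For a letter $a$, obtain $\sigma_n(a)$ from $\sigma^0(a)$ by replacing $D^0$ with $D$ in one copy of $Z$. For $w\in W_{n+1}$, obtain $\sigma_n(w)$ from $\sigma_n(c_{n+1})$ by replacing the marked letters in that copy with the tiles $f_j(w)$.

For $r\in R_{n+1}$, the path $s\mapsto\sigma_n(r,s)$ has three parts. It first slides all copies of $D$ in $\sigma_n(v_r)$ to $D^0$. It then traces out the chosen moves, one at a time. Finally it slides the appropriate copies of $D^0$ back to $D$, arriving at $\sigma_n(w_r)$.

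All these strings begin and end with $c$, and $\sigma_n(c_{n+1})$ is dense. Tiles other than letters occur only within one copy of $Z$ for each new letter, or else as a single mixed tile. So (ii) and (iii) follow from the choice of $N$. ∎

We have $X_1=W_1$. Let $L_1$ be the line bundle on it with Chern class $\xi_1$. In the untwisted case this bundle is trivial.

**6.3. Proposition.** *For the algebra $B^0=\varinjlim E_n$ just constructed,*
$$K_0(B^0)/\mathbf Z\omega\cong G_0,\qquad K_1(B^0)\cong G_1,$$
*and $[1]$ corresponds to $u$. In the twisted case $\omega$ has infinite order.*

**Proof.** Only the marked tiles of $\sigma_n(w)$ vary with $w$. Hence $\xi(L_{n+1})=\sum_jf_j^*\xi(L_n)$, and (6.1.a) gives $\xi(L_n)=\xi_n$ for all $n$. By (5.2),
$$K_0(E_n)=H_n\oplus S_n\oplus\mathbf Z\xi_n,$$
and $\omega$ is represented by $\xi_n$ at every level. This proves the last assertion.

Consider a projection over $E_n$ with class $(\kappa,y)$. Its rank is constant along paths of strings. So the rank of its image at $a\in A_{n+1}$ is $\kappa(\sigma^0(a))=\kappa(\varphi(a))$. Thus $\gamma_n$ acts on first coordinates as the inclusion $H_n\to H_{n+1}$.

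In formula (1), applied over $W_{n+1}$, the Chern class of $F_i$ is the sum of the $f_j^*\xi_n$ over the marks preceding $t_i$. The second coordinate of the image is therefore
$$\sum_jf_j^*y+\sum_j\kappa(x_j)f_j^*\xi_n,$$
where $x_j$ is the part of $\sigma^0(c_{n+1})$ following the $j$-th mark. By (6.1), the map induced from $H_n\oplus S_n$ to $H_{n+1}\oplus S_{n+1}$ is $(\kappa,y)\mapsto(\kappa,y+\beta_n(\kappa))$. The limit is $G_0$. The class of the unit is $u$, as one sees at level one.

We turn to the exact sequence for $K_1$ in (5.2). Tensoring by a line bundle acts trivially on $K^1(W_{n+1})$, since that group is carried by wedge summands with $H^2=0$. So (1) shows that $\gamma_n$ induces $\sum f_j^*$ on the quotients $K^1(W_n)$. This is the inclusion $J_n\to J_{n+1}$. It remains to prove that $\gamma_n$ annihilates $\mathrm{coker}\,\partial$.

The generator belonging to $r'\in R_n$ is represented by a unitary which equals $1$ except on the tiles $(r',s)$ with $s_0<s<1$, where its determinant winds once. Its image equals $1$ on all letters of level $n+1$ and on $W_{n+1}$. Along $r\in R_{n+1}$, only the moves contribute to the winding number. By (3), that number is the $r'$-coordinate of $m(w_r)-m(v_r)$. The vector of winding numbers is thus $\partial$ applied to the function $a\mapsto m(a)_{r'}$, and its class in $K_1(E_{n+1})$ is zero. ∎

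## 7. The Range of the Invariant

**7.1. Proposition.** *The trace simplex of $B^0$ is affinely homeomorphic to $\Delta$, in such a way that the pairing with $K_0(B^0)/\mathbf Z\omega=G_0$ becomes $\rho$.*

**Proof.** Let $T_n$ be the trace simplex of $E_n$. It is the closed convex hull of the normalized traces $\tau_t$ of the representations $\lambda_t$. Let $C_n\subseteq T_n$ be the convex hull of the $\tau_a$, for $a\in A_n$.

By (1), $\gamma_n^*\tau_t$ is the average of the tile traces of level $n$ with respect to the frequency vector of $\sigma_n(t)$. So (6.2.ii) shows that every element of $\gamma_n^*(T_{n+1})$ is within $2\eta_n$ of $C_n$ in norm.

Choose a partition of unity on $X_n$, indexed by the vertices of $\Delta_n$, whose $i$-th member equals $1$ at the positions of the letters of type $i$. It defines a continuous affine map $\nu_n\colon T_n\to\Delta_n$. Define an affine map $\iota_n\colon\Delta_{n+1}\to C_n$ by $\iota_n(j)=\sum_bq^j_b\tau_b$. All these maps are contractive when the simplices $\Delta_n$ carry the $\ell_1$-metric. By (6.2.iii),
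$$\nu_n\iota_n=p_n,\qquad\|\gamma_n^*\tau-\iota_n\nu_{n+1}\tau\|\le3\eta_n\quad\text{for }\tau\in C_{n+1}.\tag{4}$$

Let $\tau=(\tau_n)$ be a trace of $B^0$. Since $\tau_{n+1}$ is within $\eta_n$ of $C_{n+1}$, we get
$$\|\tau_n-\iota_n\nu_{n+1}\tau_{n+1}\|\le5\eta_n,\qquad\|\nu_n\tau_n-p_n\nu_{n+1}\tau_{n+1}\|\le5\eta_n.$$
By the second inequality, the images of $\nu_n\tau_n$ in any fixed $\Delta_m$ converge, uniformly in $\tau$. This defines a continuous affine map $\Phi$ from the trace simplex to $\Delta$, with $\|\pi_n\Phi(\tau)-\nu_n\tau_n\|\le10\eta_n$. By the first inequality,
$$\|\tau_n-\iota_n\pi_{n+1}\Phi(\tau)\|\le10\eta_n,$$
so $\Phi$ is injective.

Given $x\in\Delta$, put $\tau^{(n)}=\iota_n\pi_{n+1}(x)\in C_n$. By (4) we have $\nu_n\tau^{(n)}=\pi_n(x)$ and $\|\gamma_n^*\tau^{(n+1)}-\tau^{(n)}\|\le3\eta_n$. The restrictions of the $\tau^{(n)}$ to each $E_m$ therefore converge in norm. The limits form a trace $\tau$ with $\|\tau_n-\tau^{(n)}\|\le6\eta_n$, and so $\Phi(\tau)=x$. Thus $\Phi$ is an affine homeomorphism.

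Finally, let $i\le n$. The value of $\tau_a$ on the class $g_i$ is the direction of $a$ evaluated at $g_i$. By (6.2.i) and (2), the value of $\tau^{(n)}$ on $g_i$ is within $5\varepsilon_n$ of $\rho(x)(g_i)$. Letting $n\to\infty$ gives $\tau_*(g_i)=\rho(x)(g_i)$. ∎

Combining (5.4), (6.3), (7.1) and (2.3), we obtain the following realization theorem. Its proof has made no use of classification.

**7.2. Theorem.** *Let $(G_0,u,G_1,\Delta,\rho)$ be a datum.*

(a) *It is the invariant of $C^*(X,h,L)$, for some minimal homeomorphism $h$ of an infinite compact space $X$ with $\dim X\le3$, and some line bundle $L$.*

(b) *If the datum is split, then $X$ and $h$ can instead be chosen so that it is the invariant of $C^*(X,h_0)$, where $h_0$ is the restriction of $h$ to the complement of a point. For this choice the invariant of $C(X)\rtimes_h\mathbf Z$ is $(G_0,u,G_1\oplus\mathbf Z,\Delta,\rho)$.*

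Together with (3.2) and (3.3), this describes the invariants of all minimal homeomorphisms of infinite compact spaces, with no hypothesis on dimension or mean dimension. They are exactly the split data in which $G_1$ has $\mathbf Z$ as a direct summand.

We can now prove the main result.

**7.3. Theorem.** *Let $B$ be a stably finite classifiable C\*-algebra.*

(a) *$B$ admits a saturated action of the circle with commutative fixed point algebra. More precisely, $B\cong C^*(X,h,L)$ for a minimal homeomorphism $h$ and a line bundle $L$.*

(b) *$B$ is the covariance algebra of a partial automorphism of a commutative C\*-algebra if and only if its invariant is split. This is also the condition for $B$ to admit a regular, semi-saturated circle action with commutative fixed point algebra.*

(c) *$B\cong C(X)\rtimes_h\mathbf Z$ for a minimal homeomorphism $h$ if and only if its invariant is split and $\mathbf Z$ is a direct summand of $K_1(B)$.*

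*In each case the underlying space can be chosen of dimension at most three.*

**Proof.** For existence, apply (7.2) to the invariant of $B$. In case (c), first replace $K_1(B)$ by a complement of $\mathbf Z$. The resulting algebra is classifiable by (2.6), and has the same invariant as $B$. It is isomorphic to $B$ by (2.5).

Conversely, suppose that $B$ is the covariance algebra of a partial automorphism of a commutative algebra. That algebra is separable, and it is unital by [10, 3.8]. So $B=C^*(X,h)$ with $X$ compact. A periodic orbit would give a quotient of the form $M_k(C(S^1))$, which is impossible because $B$ is simple. Hence (3.2) applies, and in case (c) so does (3.3).

The second sentence of (b) follows from [10, 4.6, 4.7 and 4.21]. ∎

Part (a) yields a description of the stably finite classifiable algebras which mentions neither nuclearity, nor $\mathcal Z$, nor the Universal Coefficient Theorem.

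**7.4. Corollary.** *A unital, separable, simple C\*-algebra is stably finite and classifiable if and only if it admits a saturated circle action whose fixed point algebra is commutative with finite-dimensional spectrum.*

**Proof.** Given such an action, the first spectral subspace is an imprimitivity bimodule over some $C(X)$. It is therefore given by a homeomorphism $h$ and a line bundle $L$, and the algebra is $C^*(X,h,L)$ by [1]. Simplicity forces $h$ to be minimal and $X$ to be infinite, so (2.6) applies. The converse is (7.3.a). ∎

**7.5. Corollary.** *Let $B$ be stably finite and classifiable.*

(a) *If $K_0(B)$ is torsion-free, then $B$ is the covariance algebra of a partial homeomorphism. If moreover $K_1(B)=0$, the space can be chosen of dimension at most one.*

(b) *If $K_0(B)$ and $K_1(B)$ are finitely generated, then $B$ is stably isomorphic to the crossed product of a minimal homeomorphism of a compact space if and only if $K_1(B)$ is infinite.*

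**Proof.** For (a) take $S=0$. When $K_1(B)=0$ each $W_n$ is a point, so each $X_n$ is a graph.

For (b), let $S$ be the torsion subgroup of $K_0(B)$, and let $k$ be its order. Then $k[1]$ lies in any complement of $S$, so $M_k(B)$ has split invariant. Now apply (7.3.c) and (3.3). ∎

The passage to matrices in the last proof cannot be avoided. By (7.2.a) there is a classifiable algebra $B$ with a unique trace such that
$$K_0(B)=\mathbf Z\oplus\mathbf Z/2,\qquad[1]=(2,1),\qquad K_1(B)=\mathbf Z.$$
In a splitting as in (3.1), $S$ would have to be $\mathbf Z/2$. Then $H$ would be generated by $(1,0)$ or by $(1,1)$, and neither subgroup contains $(2,1)$. Thus $M_2(B)$ is the crossed product of a minimal homeomorphism, while $B$ is not the covariance algebra of any partial homeomorphism.

## References

[1] B. Abadie, S. Eilers and R. Exel, "Morita equivalence for crossed products by Hilbert C\*-bimodules," *Trans. Amer. Math. Soc.* **350** (1998), 3043–3054.

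[2] M. S. Adamo, D. E. Archey, M. Forough, M. C. Georgescu, J. A Jeong, K. R. Strung and M. G. Viola, "C\*-algebras associated to homeomorphisms twisted by vector bundles over finite dimensional spaces," *Trans. Amer. Math. Soc.* **377** (2024), 1597–1640.

[3] J. E. Anderson and I. F. Putnam, "Topological invariants for substitution tilings and their associated C\*-algebras," *Ergodic Theory Dynam. Systems* **18** (1998), 509–537.

[4] J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter, "Nuclear dimension of simple C\*-algebras," *Invent. Math.* **224** (2021), 245–290.

[5] A. Connes, "An analogue of the Thom isomorphism for crossed products of a C\*-algebra by an action of $\mathbf R$," *Adv. Math.* **39** (1981), 31–55.

[6] R. J. Deeley, I. F. Putnam and K. R. Strung, "Constructing minimal homeomorphisms on point-like spaces and a dynamical presentation of the Jiang–Su algebra," *J. Reine Angew. Math.* **742** (2018), 241–261.

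[7] R. J. Deeley, I. F. Putnam and K. R. Strung, "Classifiable C\*-algebras from minimal $\mathbf Z$-actions and their orbit-breaking subalgebras," *Math. Ann.* **388** (2024), 703–729.

[8] G. A. Elliott, "An invariant for simple C\*-algebras," Canadian Mathematical Society 1945–1995, Vol. 3, 1996, 61–90.

[9] G. A. Elliott, G. Gong, H. Lin and Z. Niu, "On the classification of simple amenable C\*-algebras with finite decomposition rank, II," *J. Noncommut. Geom.* **19** (2025).

[10] R. Exel, "Circle actions on C\*-algebras, partial automorphisms, and a generalized Pimsner–Voiculescu exact sequence," *J. Funct. Anal.* **122** (1994), 361–401.

[11] R. Exel, "Approximately finite C\*-algebras and partial automorphisms," *Math. Scand.* **77** (1995), 281–288.

[12] T. Giordano, I. F. Putnam and C. F. Skau, "Topological orbit equivalence and C\*-crossed products," *J. Reine Angew. Math.* **469** (1995), 51–111.

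[13] G. Gong, H. Lin and Z. Niu, "A classification of finite simple amenable $\mathcal Z$-stable C\*-algebras, I and II," *C. R. Math. Acad. Sci. Soc. R. Can.* **42** (2020), 63–450 and 451–539.

[14] R. H. Herman, I.�F. Putnam and C. F. Skau, "Ordered Bratteli diagrams, dimension groups and topological dynamics," *Internat. J. Math.* **3** (1992), 827–864.

[15] T. Katsura, "On C\*-algebras associated with C\*-correspondences," *J. Funct. Anal.* **217** (2004), 366–401.

[16] A. J. Lazar and J. Lindenstrauss, "Banach spaces whose duals are $L_1$ spaces and their representing matrices," *Acta Math.* **126** (1971), 165–193.

[17] X. Li, "Every classifiable simple C\*-algebra has a Cartan subalgebra," *Invent. Math.* **219** (2020), 653–699.

[18] P. S. Muhly, J. N. Renault and D. P. Williams, "Equivalence and isomorphism for groupoid C\*-algebras," *J. Operator Theory* **17** (1987), 3–22.

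[19] B. H. Neumann and T. Taylor, "Subsemigroups of nilpotent groups," *Proc. Roy. Soc. Ser. A* **274** (1963), 1–4.

[20] I. F. Putnam, "The C\*-algebras associated with minimal homeomorphisms of the Cantor set," *Pacific J. Math.* **136** (1989), 329–353.

[21] C. Schafhauser, A. Tikuisis and S. White, "Nuclear C\*-algebras: 99 problems," arXiv:2506.10902.

[22] J. Stallings, "Homology and central series of groups," *J. Algebra* **2** (1965), 170–181.

[23] A. Tikuisis, S. White and W. Winter, "Quasidiagonality of nuclear C\*-algebras," *Ann. of Math.* **185** (2017), 229–284.

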